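\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fs}{\omega_{\mathrm{FS}}}
\newcommand{\suchthat}{\mathrel{;}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}

\title[Exhaustions that cannot be chosen continuous]{Plurisubharmonic exhaustions \\ that cannot be chosen continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

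\begin{abstract}
In every dimension at least seven, we construct a quasi-projective manifold that has a locally bounded plurisubharmonic exhaustion function but no continuous one. Thus the definitions of pseudoconvexity by upper semicontinuous and by continuous exhaustions, which agree for domains in $\C^n$ and for complex surfaces, differ in general. The manifold is the total space of the dual of a nef and big line bundle that has a bounded semipositive metric but no continuous semipositive metric.
\end{abstract}

\maketitle

\section{Introduction}

A plurisubharmonic function $u\colon M\to[-\infty,\infty)$ on a complex manifold is called an \textit{exhaustion} if $\{u<c\}$ is relatively compact for every $c\in\R$. Depending on the regularity required of $u$, one obtains three notions of pseudoconvexity:
\begin{enumerate}
\item[(A)] $M$ has a plurisubharmonic exhaustion;
\item[(B)] $M$ has a continuous plurisubharmonic exhaustion;
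\item[(C)] $M$ has a smooth plurisubharmonic exhaustion.
\end{enumerate}
For domains in $\C^n$ their equivalence is classical. Regularity is also immaterial for real-valued \textit{strictly} plurisubharmonic exhaustions, by theorems of Richberg~\cite{richberg} and Forn\ae ss and Narasimhan~\cite{fornaess-narasimhan}. On general manifolds all three notions are in use. Condition (C) is weak $1$-completeness, Nakano asked in 1980 whether it follows from (B), and (A) is the definition adopted in Demailly's thesis; see the introduction of \cite{chen-xiao} for this history. Chen and Xiao~\cite{chen-xiao} recently proved that the three conditions are equivalent for surfaces. They also answered Nakano's question by constructing a threefold that has a locally Lipschitz plurisubharmonic exhaustion but none of class $C^1$. This leaves the problem of whether (A) implies (B). We show that it does not.

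There is a parallel problem for a line bundle $L$ on a compact manifold. A singular Hermitian metric on $L$ is \textit{semipositive} if its local weights $-\log|e|$, where $e$ is a holomorphic frame, are plurisubharmonic. It is \textit{bounded} if the weights are locally bounded, and \textit{continuous} if they are real-valued and continuous. By \cite[Theorem~3.4 and Proposition~3.5]{chen-xiao}, the total space of $L^{-1}$ satisfies (A), (B) or (C) exactly when $L$ has a bounded, continuous or smooth semipositive metric, respectively.

A nef line bundle need not have a bounded semipositive metric \cite{dps}, even if it is big \cite[Example~5.4]{begz}. On Grauert's ruled surfaces there are nef and big line bundles that have no smooth semipositive metric \cite{koike,zhang} but do have a Lipschitz one \cite{chen-xiao}. Real classes on K3 surfaces that have positive representatives with H\"older potentials, but no smooth ones, were found earlier in \cite{filip-tosatti}; see \cite{tosatti} for a survey. The recent preprint \cite{polar} gives a nef class whose least singular potential is $-\infty$ on a proper dense subset, and so is unbounded. To our knowledge, no class separating bounded from continuous potentials was known.

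Our main result, Theorem~\ref{main}, provides for each $n\geq6$ a projective manifold of dimension $n$ and a nef and big line bundle $L$ on it with two properties:
\begin{itemize}
\item $L$ has a bounded semipositive metric;
\item there is a fiber of $L^{-1}$ on which every continuous plurisubharmonic function on the total space of $L^{-1}$ is constant.
\end{itemize}
In particular, the total space satisfies (A) but not (B).

In Sections~\ref{sec:one} and~\ref{sec:system} we exhibit three inequalities of the form $v(\lambda,Az)\leq v(\lambda,Bz)$, where $A$ and $B$ are linear maps depending on a complex parameter $\lambda$. Iterating them shows that $v$ does not increase under one projection when $\lambda=2^{-n}$, and under another when $\lambda=-2^{-n}$. A continuous solution inherits both properties at $\lambda=0$. This prevents it from growing, because the product of the two projections has the eigenvalue $4$. A plurisubharmonic solution need not inherit either property, since the two sequences have neighborhoods that are thin at the origin. In Section~\ref{sec:gluing} we prove a gluing result for metrics that agree along an algebraic set. In Section~\ref{sec:curves} we use it to build a manifold on which the inequalities are imposed by the maximum principle. Section~\ref{sec:main} completes the proof.

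Throughout, $dd^c=\frac{i}{\pi}\partial\bar\partial$, and $\PP(V)$ is the space of lines in $V$. The form $\fs=\frac12dd^c\log(1+|\lambda|^2)$ is the curvature of the standard metric on $\OO_{\PP^1}(1)$. For a smooth closed real $(1,1)$-form $\theta$, a function is $\theta$-plurisubharmonic if its sum with each local potential of $\theta$ is plurisubharmonic. The letter $C$ denotes constants that may change from line to line.

\section{Two functions of one variable}\label{sec:one}

We will measure continuity with the increasing function
\[
\mu(r)=\big(\log(e+1/r)\big)^{-2}\quad(r>0),\qquad \mu(0)=0.
\]

\begin{definition}
A real function $f$ on a manifold is \textit{$\mu$-continuous} if on each compact set it satisfies an estimate $|f(p)-f(q)|\leq C\mu(\dist(p,q))$, for some Riemannian distance.
\end{definition}

For fixed $C_0,\alpha>0$ we have $\mu(C_0r^\alpha)\leq C\mu(r)$ and $\min\{r^\alpha,1\}\leq C\mu(r)$. Thus $\mu$-continuity is a local property, and locally H\"older functions have it. It is preserved by sums, by maxima and by composition with smooth maps. We also record that
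\begin{equation}\label{scaling}
\mu(2^nr)\leq(1+n)^2\mu(r),\qquad n\geq0,
\end{equation}
which follows from $\log(e+1/r)\leq n\log2+\log(e+2^{-n}/r)$.

Put $a_n=2^{-n}$ for $n\geq0$, and $S=\{0\}\cup\{a_n\suchthat n\geq0\}$. Our first function is the classical example of a discontinuous subharmonic function. Functions of this kind also underlie Forn\ae ss's counterexample \cite{fornaess} to plurisubharmonic approximation on non-pseudoconvex domains.

\begin{lemma}\label{thin}
There exist a constant $K\geq1$, a set $E\subset\C$ and a $7\fs$-subharmonic function $c\colon\PP^1\to[-K,0]$, continuous near $\infty$, such that
\begin{enumerate}
\item $c(\lambda)+\log2\leq c(-\lambda)$ for $\lambda\in E$;
\item $\log(1/|\lambda-a_n|)\leq K2^{n/4}$ for $\lambda\in\C\setminus E$ and $n\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chordal distance
\[
\ch(\lambda,a)=\frac{|\lambda-a|}{\sqrt{(1+|\lambda|^2)(1+|a|^2)}}
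\]
is at most $\min\{1,|\lambda-a|\}$. Set
\[
g(\lambda)=\sum_{n\geq0}2^{-n/4}\log\ch(\lambda,a_n).
\]
The terms are non-positive, the series converges uniformly near $\infty$, and $\sum2^{-n/4}<7$. Hence $g$ is $7\fs$-subharmonic on $\PP^1$ and continuous near $\infty$.

If $\operatorname{Re}\lambda\leq0$, then $|\lambda-a_n|^2\geq|\lambda|^2+a_n^2\geq a_n^2(1+|\lambda|^2)$, so $\ch(\lambda,a_n)\geq a_n/\sqrt2$. We may therefore choose $K\geq1$ such that $g\geq-K+\log2$ on the closed left half-plane. Let
\[
c=\max\{g,-K\},\qquad E=\{\lambda\in\C\suchthat g(\lambda)<-K\}.
\]
A point $\lambda\in E$ has positive real part and satisfies $c(\lambda)=-K$, which gives (1). Outside $E$, every term of the series is at least $-K$, which gives (2).
\end{proof}

We fix $K$, $E$ and $c$ from now on. The second function vanishes on $S$, and yet is bounded below by a multiple of $|a|$ at all points $a\notin E$ near the origin.

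\begin{lemma}\label{slack}
There exist a $\mu$-continuous subharmonic function $\psi\geq0$ on $\C$ and a constant $0<b<1$ such that
\begin{enumerate}
\item $\psi=0$ on $S$, and $\psi(a)=\log(|a|/2)$ for $|a|\geq8$;
\item $\psi(a/2)\leq\psi(a)$ for all $a$;
\item $e^{\psi(a)}\geq1+b\dist(a,S)$ for all $a$;
\item $e^{\psi(a)}\geq1+b|a|$ for $a\notin E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The discs $\Delta_n=\{|2^na-1|\leq1/4\}$, $n\geq0$, are pairwise disjoint. The function
\[
q(a)=(\log|a-1|)^{-2},\qquad q(1)=0,
\]
is subharmonic near $\Delta_0$, since $s\mapsto s^{-2}$ is convex and increasing for $s<0$. It is $\mu$-continuous there, since $r\mapsto(\log r)^{-2}$ is increasing and concave on $[0,e^{-3}]$. On $\Delta_0$ we have $q\leq(\log4)^{-2}<\sqrt{3/4}\leq|a|^{1/2}$.

Choose a smooth function $0\leq\eta\leq1$ with compact support in the interior of $\Delta_0$, equal to $1$ near $a=1$. Since $|a|^{1/2}$ is strictly subharmonic near $\Delta_0$, so is $|a|^{1/2}+\varepsilon\eta(a)\log|a-1|$ for some small $\varepsilon>0$. Thus
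\[
h(a)=\max\big\{|a|^{1/2}+\varepsilon\eta(a)\log|a-1|,\ q(a)\big\}
\]
is subharmonic near $\Delta_0$ and satisfies $q\leq h\leq|a|^{1/2}$ on $\Delta_0$. It equals $q$ near $1$ and $|a|^{1/2}$ near $\partial\Delta_0$. Let $k=h-|a|^{1/2}$ on $\Delta_0$ and $k=0$ elsewhere. Then $k\leq0$, and $|k(a)-k(a')|\leq C\mu(|a-a'|)$ on all of $\C$. Define
\[
\psi_0(a)=|a|^{1/2}+\sum_{n\geq0}2^{-n/2}k(2^na).
\]
By \eqref{scaling}, $\psi_0$ is $\mu$-continuous. It equals $2^{-n/2}h(2^na)$ on $\Delta_n$ and $|a|^{1/2}$ outside these discs. Hence $0\leq\psi_0\leq|a|^{1/2}$, $\psi_0$ vanishes on $S$, and $\psi_0$ is subharmonic on $\C\setminus\{0\}$. The submean inequality at the origin is trivial, so $\psi_0$ is subharmonic on $\C$. Moreover,
\begin{equation}\label{halving}
\psi_0(a/2)=2^{-1/2}\psi_0(a)+k(a/2)\leq\psi_0(a).
\end{equation}

We next bound $\psi_0$ from below on $\{|a|\leq8\}$. Outside the discs,
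\[
\psi_0(a)\geq|a|/3\geq\dist(a,S)/3.
\]
For $a\in\Delta_n$, put $r=2^n|a-a_n|$. Since $r(\log r)^2\leq1$ on $(0,1)$,
\[
\psi_0(a)\geq2^{-n/2}(\log r)^{-2}\geq2^{-n/2}r\geq\dist(a,S).
\]
If in addition $a\notin E$, then $0<\log(1/r)\leq K2^{n/4}$ by Lemma~\ref{thin}, and so
\[
\psi_0(a)\geq2^{-n}K^{-2}\geq|a|/(2K^2).
\]

Finally, set
\[
\psi(a)=\begin{cases}
\max\{\psi_0(a)/4,\ \log(|a|/2)\},&|a|\leq8,\\
\log(|a|/2),&|a|>8.
\end{cases}
\]
As $\psi_0/4<1<\log4$ on $\{|a|\leq8\}$, the two formulas agree near $|a|=8$. Thus $\psi$ is subharmonic and $\mu$-continuous, and (1) holds. Property (2) follows from \eqref{halving} when $|a|\leq8$, and from $\psi(a/2)\leq\max\{1,\log(|a|/4)\}$ when $|a|>8$. Since $e^\psi\geq1+\psi_0/4$ for $|a|\leq8$ and $e^\psi\geq1+|a|/4$ for $|a|\geq8$, properties (3) and (4) hold with $b=1/(12K^2)$.
\end{proof}

\section{A system of inequalities}\label{sec:system}

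Consider the projections of $\C^2$ given by
\[
Q_+(x_1,x_2)=(x_1,2x_1),\qquad Q_-(x_1,x_2)=(2x_2,x_2),
\]
and put
\[
\delta=\frac{b}{1+2e^K},\qquad R_\pm(a)=(1-\delta a)I+\delta aQ_\pm.
\]
Let $H=\C^2\oplus\C^2$. For $\lambda\in\C$, define linear maps $A_0,B_0\colon H\to H$ and $A_\pm,B_\pm\colon\C^2\to H$ by
\begin{align*}
A_0(x,y)&=(x,y/2),& B_0(x,y)&=(x,y),\\
A_\pm x&=\big(R_\pm(\pm\lambda)x,\ R_\pm(\pm\lambda)x\big),& B_\pm x&=(x,\pm\lambda x).
\end{align*}
We are interested in functions $v$ that satisfy
\begin{equation}\label{system}
v(\lambda,A_jz)\leq v(\lambda,B_jz),\qquad j\in\{0,+,-\},
\end{equation}
for all $\lambda\in\C$ and all $z$. We first find a solution in the following class, whose members may be discontinuous in $\lambda$.

\begin{definition}\label{admissible}
Let $V$ be a finite-dimensional Hermitian space. A function $v\colon\PP^1\times V\to[-\infty,\infty)$ is \textit{admissible} if
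\begin{enumerate}
\item $v(\lambda,\zeta z)=v(\lambda,z)+\log|\zeta|$ for $\zeta\in\C$, and $v-\log|z|$ is bounded on $\{z\neq0\}$;
\item $v$ is $7\fs$-plurisubharmonic, where $\fs$ is pulled back from $\PP^1$;
\item $v(\lambda,\cdot)$ is $\mu$-continuous on $V\setminus\{0\}$, with constants independent of $\lambda$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{solution}
The system \eqref{system} has an admissible solution $v$ on $\PP^1\times H$ that is continuous at each point of $\{\infty\}\times(H\setminus\{0\})$.
\end{proposition}

\begin{proof}
Define $\ell$ on $\C^2$ by
\[
\ell(s,t)=\log|s|+\psi(t/s)\quad(s\neq0),\qquad \ell(0,t)=\log(|t|/2).
\]
Since $\ell=\log(|t|/2)$ on $\{|t|>8|s|\}$, it is plurisubharmonic and $\mu$-continuous on $\C^2\setminus\{0\}$. By homogeneity, $\ell-\log|(s,t)|$ is bounded there, so $\ell$ is plurisubharmonic on $\C^2$. Set
\[
v(\lambda,x,y)=\max\big\{c(-\lambda)+\ell(x_1,y_1),\ c(\lambda)+\ell(x_2,y_2)\big\}.
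\]
Conditions (1) and (2) of Definition~\ref{admissible} are clear. Near a nonzero point of $H$ at which one of the pairs $(x_i,y_i)$ vanishes, the corresponding entry of the maximum may be dropped for all $\lambda$, because $c$ is bounded. Condition (3) follows, as does the continuity at $\lambda=\infty$.

The inequality for $j=0$ follows from Lemma~\ref{slack}(2). For the other two, introduce the norms
\[
\|x\|_\lambda=\max\big\{e^{c(-\lambda)}|x_1|,\ e^{c(\lambda)}|x_2|\big\},
\]
and use the same notation for the associated operator norms. Then
\[
v(\lambda,x,ax)=\log\|x\|_\lambda+\psi(a).
\]
Since $\psi(1)=0$, the inequality for $j=+$ amounts to
\begin{equation}\label{operator}
\|R_+(\lambda)\|_\lambda\leq e^{\psi(\lambda)}.
\end{equation}
Note that $\|Q_+\|_\lambda=\max\{1,2e^{c(\lambda)-c(-\lambda)}\}\leq2e^K$. If $\lambda\notin E$, Lemma~\ref{slack}(4) gives
\[
\|R_+(\lambda)\|_\lambda\leq1+\delta(1+2e^K)|\lambda|=1+b|\lambda|\leq e^{\psi(\lambda)}.
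\]
If $\lambda\in E$, then $\|Q_+\|_\lambda=1$ by Lemma~\ref{thin}(1), and therefore
\[
\|R_+(\lambda)\|_\lambda\leq|1-\delta\lambda|+\delta|\lambda|\leq1+2\delta\dist(\lambda,S)\leq e^{\psi(\lambda)}.
\]
The middle inequality holds because $|1-\delta\lambda|+\delta|\lambda|$ is $2\delta$-Lipschitz and equals $1$ on $S$, and the last is Lemma~\ref{slack}(3). This proves \eqref{operator}.

Interchanging $x_1$ and $x_2$ turns $Q_+$ into $Q_-$ and $\|\cdot\|_{-\lambda}$ into $\|\cdot\|_\lambda$. Hence
\[
\|R_-(-\lambda)\|_\lambda=\|R_+(-\lambda)\|_{-\lambda}\leq e^{\psi(-\lambda)},
\]
which is the inequality for $j=-$.
\end{proof}

Continuous solutions of \eqref{system} cannot grow in all directions. This is already visible on vectors of the form $(x,ax)$, so we state the result in terms of $f(\lambda,x,a)=v(\lambda,x,ax)$.

\begin{lemma}\label{rigid}
Let $f$ be a continuous real function on $\C\times(\C^2\setminus\{0\})\times\C$ such that
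\[
f(\lambda,x,a/2)\leq f(\lambda,x,a),\qquad f(\pm a_n,R_\pm(a_n)x,1)\leq f(\pm a_n,x,a_n)
\]
for all $\lambda,x,a$ and all $n\geq0$. Then $f(0,4x,1)\leq f(0,x,1)$ whenever $x$ is a nonzero multiple of $(2,1)$.
\end{lemma}

\begin{proof}
The maps $R_\pm(a_n)$ are invertible, since $0<\delta a_n<1$. Using the second inequality once and the first $n$ times, we obtain
\[
f(\pm a_n,R_\pm(a_n)x,1)\leq f(\pm a_n,x,1).
\]
This may be iterated, and
\[
R_\pm(a_n)^k=Q_\pm+(1-\delta a_n)^k(I-Q_\pm)\longrightarrow Q_\pm\qquad(k\to\infty).
\]
Let first $k\to\infty$ and then $n\to\infty$. By continuity, $f(0,Q_\pm x,1)\leq f(0,x,1)$ whenever $x_1x_2\neq0$. It remains to note that $Q_+(2,1)=(2,4)$ and $Q_-(2,4)=4\cdot(2,1)$.
\end{proof}

\section{Gluing metrics along an algebraic set}\label{sec:gluing}

The next proposition produces a global semipositive metric from local ones that agree only along an algebraic set $Z$. To do so, we replace the ambient manifold by one in which there is positivity to spare outside $Z$.

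\begin{proposition}\label{gluing}
Let $P$ be a connected projective manifold and $Z\subsetneq P$ a non-empty closed algebraic subset. Let $F$ be a line bundle on $P$ with a smooth metric of curvature $\theta$. Suppose that $Z$ is covered by finitely many open sets $P_i\subset P$, carrying locally bounded $\theta$-plurisubharmonic functions $\varphi_i$, and that on each compact subset of $P_i\cap P_j$ there is an estimate
\begin{equation}\label{agree}
|\varphi_i-\varphi_j|\leq C\mu(\dist(\cdot,Z)).
\end{equation}
Then there exist a connected projective manifold $X_0$, a surjective morphism $\pi\colon X_0\to P$, a smooth divisor $D\subset X_0$ and a closed embedding $Z\hookrightarrow X_0\setminus D$, on whose image $\pi$ is the identity, such that
\begin{enumerate}
\item $\OO(D)$ has a smooth semipositive metric whose curvature is strictly positive on $X_0\setminus(Z\cup D)$;
\item $\pi^*F\otimes\OO(mD)$ has a bounded semipositive metric for some integer $m>0$.
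\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1.} We construct $X_0$. Choose a very ample line bundle $\mathcal{A}$ on $P$ such that $Z$ is the common zero set of sections $s_1,\dots,s_r$ of $\mathcal{A}$. Give $\mathcal{A}$ a smooth metric with positive curvature $\omega$. Choose sections $h_1,\dots,h_l$ of $\mathcal{A}^2$ without common zeros, and put $G=(\mathcal{A}^{-1})^{\oplus rl}$. The bundle map
\[
\OO_P\oplus G\to\mathcal{A}^{\oplus r},\qquad(w_*,w)\mapsto\Big(\sum_{j=1}^lh_jw_{ij}-w_*s_i\Big)_{1\leq i\leq r},
\]
is surjective already on $G$. Its kernel $\mathcal{K}$ is therefore a vector bundle, and the functional $w_*$ is nonzero on every fiber of $\mathcal{K}$. Let
\[
X_0=\PP(\mathcal{K}),\qquad D=\{w_*=0\},
\]
and let $\pi$ be the projection. Normalizing $w_*=1$ identifies $X_0\setminus D$ with the closed submanifold
\begin{equation}\label{affine}
\Big\{w\suchthat\sum_jh_jw_{ij}=s_i\text{ for }1\leq i\leq r\Big\}
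\end{equation}
of the total space of $G$. This submanifold meets the zero section exactly over $Z$, which gives the embedding of $Z$. We write $X^*=X_0\setminus(Z\cup D)$ and omit $\pi^*$ from the notation.

Put $\tau=\log|w|$ and $\gamma=\frac{i}{\pi}\partial\tau\wedge\bar\partial\tau$. In a local frame of $\mathcal{A}^{-1}$,
\[
\tau=\rho+\tfrac12\log\sum|w_{ij}|^2,\qquad dd^c\rho=\omega.
\]
Hence $dd^c\tau\geq\omega$ off the zero section of $G$. The kernel of $dd^c\tau$ there is the radial direction in the fiber, on which $\gamma$ is positive. It follows that the smooth function $\beta=\frac12\log(1+|w|^2)$ is strictly plurisubharmonic off the zero section. The section $w_*$ of $\OO_{\PP(\mathcal{K})}(1)=\OO(D)$ has norm $e^{-\beta}$ in the natural smooth metric. The curvature $\theta_D$ of this metric thus equals $dd^c\beta$ on $X_0\setminus D$, which proves (1).

\textit{Step 2.} We bound the differences $\varphi_i-\varphi_j$ in terms of $\tau$. Let
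\[
\chi(t)=t+\sqrt{1+t^2},\qquad\kappa(t)=\chi'(t)=\frac{1}{\sqrt{1+t^2}\,\big(\sqrt{1+t^2}-t\big)}.
\]
Then $\kappa'(t)=(1+t^2)^{-3/2}$, and
\begin{equation}\label{kappa}
\frac{1}{2(1+t^2)}\leq\kappa\leq2,\qquad0<\kappa'\leq2\kappa,\qquad|\kappa''|\leq2\kappa'.
\end{equation}
For $t\leq0$ we have $\mu(e^t)\leq2/(1+t^2)$, and for $t\geq0$ we have $\kappa(t)\geq1$. Hence $\mu(e^t)\leq4\kappa(t)$ for all $t$.

We may assume that the sets $P_i$ cover $P$. Indeed, one can add finitely many coordinate balls disjoint from $Z$, each with a smooth $\theta$-plurisubharmonic function, and \eqref{agree} is automatic on compact sets disjoint from $Z$. Choose open sets $U_i\Subset P_i$ and smooth functions $0\leq\eta_i\leq1$ with compact support in $U_i$, such that $\max_i\eta_i=1$ everywhere on $P$.

By the \L ojasiewicz inequality, $\dist(\cdot,Z)\leq C|s|^\alpha$ on $P$ for some $\alpha>0$. By \eqref{affine}, $|s|\leq C|w|$ on $X_0\setminus D$. Together with \eqref{agree}, this yields a constant $C_1>0$ such that
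\begin{equation}\label{difference}
|\varphi_i-\varphi_j|\leq C_1\kappa(\tau)\qquad\text{on }X^*\cap\pi^{-1}(U_i\cap U_j).
\end{equation}

\textit{Step 3.} We glue. On $X^*$, with $\kappa$ and its derivatives evaluated at $\tau$,
\begin{align*}
dd^c(\eta_i\kappa)&=\kappa\,dd^c\eta_i+\kappa'\,\tfrac{i}{\pi}\big(\partial\eta_i\wedge\bar\partial\tau+\partial\tau\wedge\bar\partial\eta_i\big)+\eta_i\kappa''\gamma+\eta_i\kappa'\,dd^c\tau\\
&\geq\kappa\,dd^c\eta_i-\kappa'\big(\tfrac{i}{\pi}\partial\eta_i\wedge\bar\partial\eta_i+\gamma\big)-|\kappa''|\gamma\\
&\geq-C_2(\kappa\omega+\kappa'\gamma).
\end{align*}
The last line uses \eqref{kappa} and the fact that $\eta_i$ is a smooth function on the compact manifold $P$. On the other hand,
\[
dd^c\chi(\tau)=\kappa\,dd^c\tau+\kappa'\gamma\geq\kappa\omega+\kappa'\gamma.
\]
Fix a positive integer $k\geq C_1C_2$. Then
\[
u_i=\varphi_i+C_1\eta_i\kappa(\tau)+k\chi(\tau)
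\]
is $\theta$-plurisubharmonic on $X^*\cap\pi^{-1}(U_i)$. For $p\in X^*$, define
\[
u(p)=\max\{u_i(p)\suchthat\pi(p)\in U_i\}.
\]
Over a point of $U_i$ where $\eta_i=0$ and $\eta_j=1$, we have $u_i\leq u_j$ by \eqref{difference}. Hence, in a neighborhood of any $p\in X^*$, the function $u$ is the maximum of those $u_i$ for which $\pi(p)\in\operatorname{supp}\eta_i$. Thus $u$ is $\theta$-plurisubharmonic on $X^*$.

The functions $\varphi_i|_{U_i}$, $\kappa$ and $\chi(t)-\log(1+e^{2t})$ are all bounded. Therefore $u-2k\beta$ is a bounded $(\theta+2k\theta_D)$-plurisubharmonic function on $X^*$. It extends as such across the proper analytic subset $Z\cup D$ of $X_0$. This proves (2) with $m=2k$.
\end{proof}

\begin{remark}
Patching by maxima of functions perturbed by cut-offs goes back to Richberg~\cite{richberg}. Chen and Xiao \cite[Lemma~2.4]{chen-xiao} absorb a curvature error along a smooth negative curve using the norm of its defining section. The function $\chi(\tau)$ plays that role here, and its slow decay along $Z$ is what allows the modulus $\mu$. Step~1 is in the spirit of the constructions of singularities with prescribed exceptional set in \cite{kapovich-kollar}.
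\end{remark}

\section{From inequalities to compact curves}\label{sec:curves}

A compact curve forces a plurisubharmonic function to take equal values at two points. We therefore rewrite \eqref{system} as a system of equalities. Let $v$ be given by Proposition~\ref{solution}, let $W=H\oplus H$, and put
\[
\hat v(\lambda,(z,z'))=\max\{v(\lambda,z),v(\lambda,z')\}.
\]
This function is admissible on $\PP^1\times W$. As before, an entry of the maximum may be dropped near a nonzero point where its vector argument vanishes.

For $\lambda\in\C$, let $\Gamma(\lambda)\subset W\oplus W$ be the union of the following five linear subspaces:
\begin{gather*}
\{(p,p)\suchthat p\in W\},\qquad\big\{\big((z,z'),(z,e^{i}z')\big)\suchthat z,z'\in H\big\},\\
\big\{\big((A_jz,B_jz),(B_jz,0)\big)\suchthat z\text{ in the domain of }B_j\big\},\qquad j\in\{0,+,-\}.
\end{gather*}
All that matters about $e^i$ is that its powers are dense in the unit circle. The maps $A_\pm$ and $B_\pm$ are affine in $\lambda$, and we define $\Gamma(\infty)$ by replacing them with the limits of $A_\pm/\lambda$ and $B_\pm/\lambda$.

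Each $B_j$ is injective, also at $\lambda=\infty$. Hence both components of a nonzero element of $\Gamma(\lambda)$ are nonzero. By \eqref{system}, and by continuity when $\lambda=\infty$,
\begin{equation}\label{equalities}
\hat v(\lambda,p)=\hat v(\lambda,p')\qquad\text{for }\lambda\in\PP^1,\ (p,p')\in\Gamma(\lambda).
\end{equation}

Let
\[
P=\PP^1\times\PP^1\times\PP(W\oplus W),
\]
with points $(\lambda,[t_0:t_1],[\xi_0:\xi_1])$, where $\xi_0,\xi_1\in W$. The set
\[
\big\{(\lambda,[t_0:t_1:\xi_0:\xi_1])\in\PP^1\times\PP(\C^2\oplus W\oplus W)\suchthat t\neq0,\ \xi\neq0\big\}
\]
is a principal $\C^*$-bundle over $P$ for the action $\zeta\cdot[t:\xi]=[t:\zeta\xi]$. We regard it as the complement of the zero section in a line bundle $N\to P$, and set
\[
F=N^{-1}\otimes\OO_{\PP^1}(7),
\]
where the second factor is pulled back by $\lambda$.

For a nonzero $(p,p')\in\Gamma(\lambda)$, the total space of $N$ contains the projective line
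\[
\Lambda(\lambda,p,p')=\big\{(\lambda,[t_0:t_1:t_0p:t_1p'])\suchthat[t_0:t_1]\in\PP^1\big\}.
\]
Let $Z\subset P$ be the union of the projections of all these lines.

\begin{lemma}\label{hypotheses}
The triple $(P,Z,F)$ satisfies the hypotheses of Proposition~\ref{gluing}.
\end{lemma}

\begin{proof}
Each of the five families of subspaces is parametrized by injective linear maps that are either constant or homogeneous of degree one in the homogeneous coordinates of $\lambda$. Thus $Z$ is the union of the images of five morphisms
\[
\PP^1\times\PP^1\times\PP^{d}\to P,\qquad d\leq7,
\]
each of which preserves the first coordinate $\lambda$. In particular $Z$ is closed and algebraic, and $Z\neq P$ since $\dim P=17$.

Give $P$ a product metric. For $q\in P$, take a nearest point of $Z$, lift it by one of the five morphisms, replace its first coordinate by that of $q$, and map it back. Since the morphisms are Lipschitz, we obtain a point $q'$ with
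\begin{equation}\label{samefiber}
q'\in Z,\qquad\lambda(q')=\lambda(q),\qquad\dist(q,q')\leq C\dist(q,Z).
\end{equation}

Fix a smooth norm $|\cdot|$ on $N$, and let $\theta$ be the curvature of the induced metric on $F$. Thus $\theta=dd^c\log|e|+7\fs$ for a local holomorphic frame $e$ of $N$. The open sets $P_i=\{t_i\neq0,\ \xi_i\neq0\}$, $i=0,1$, cover $Z$. For a vector $e=(\lambda,[t:\xi])$ of $N$ over $P_i$, put
\[
\varphi_i=\hat v(\lambda,\xi_i/t_i)-\log|e|.
\]
Since $\hat v$ is admissible, $\varphi_i$ descends to a locally bounded $\theta$-plurisubharmonic function on $P_i$. By \eqref{equalities}, $\varphi_0=\varphi_1$ on $Z\cap P_0\cap P_1$.

It suffices to verify \eqref{agree} at those points $q$ of a given compact subset of $P_0\cap P_1$ that are close to $Z$. For such $q$, the point $q'$ of \eqref{samefiber} lies in a fixed larger compact subset of $P_0\cap P_1$. As $q$ and $q'$ have the same coordinate $\lambda$, condition (3) of Definition~\ref{admissible} gives
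\begin{align*}
|\varphi_0(q)-\varphi_1(q)|&\leq|\varphi_0(q)-\varphi_0(q')|+|\varphi_1(q')-\varphi_1(q)|\\
&\leq C\mu(\dist(q,Z)).\qedhere
\end{align*}
\end{proof}

Only a small part of $Z$ is needed to constrain continuous functions. Let $\mathcal{T}$ be the set of triples $(\lambda,z,z')\in\C\times H\times H$ with $z\neq0$ that have one of the forms
\[
(z,z')=\big((x,ax/2),(x,ax)\big),\qquad(z,z')=(A_\pm x,B_\pm x),
\]
where $x\in\C^2\setminus\{0\}$ and $a\in\C$. For such a triple and for $\zeta\in\C$, write
\[
p_\zeta=(z,\zeta z'),\qquad p'=(z',0).
\]
By the definition of $\Gamma(\lambda)$, the four lines
\begin{equation}\label{lines}
\Lambda(\lambda,p_\zeta,p_\zeta),\quad\Lambda(\lambda,p_\zeta,p_{e^i\zeta}),\quad\Lambda(\lambda,p_1,p'),\quad\Lambda(\lambda,p',p')
\end{equation}
lie over $Z$. Let $Z'\subset Z$ be the Zariski closure of the union of their projections, taken over all triples in $\mathcal{T}$ and all $\zeta$. Multiplying $x$ by a nonzero scalar does not change these projections. Their points are therefore parametrized algebraically by $\lambda$, $[x]\in\PP^1$, $a$, $\zeta$ and $[t]\in\PP^1$, so
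\begin{equation}\label{dimension}
\dim Z'\leq5.
\end{equation}
Let $N'$ be the part of the total space of $N$ that lies over $Z'\cap\{\lambda\neq\infty\}$.

\begin{definition}
A real function $U$ on a complex space has the \textit{maximum property} if, for every holomorphic map $g$ from a connected Riemann surface into the space, $U\circ g$ is constant whenever it attains its supremum.
\end{definition}

\begin{proposition}\label{obstruction}
There is a point $o\in Z'\cap\{\lambda=0\}$ such that every continuous function $U$ on $N'$ with the maximum property is bounded above on the fiber $N_o$.
\end{proposition}

\begin{proof}
Write $\iota(\lambda,p)=(\lambda,[1:0:p:0])$ for $p\in W\setminus\{0\}$. Let $o$ be the point of $P$ below $\iota(0,((x_*,x_*),0))$, where $x_*=(2,1)$.

Let $U$ be as in the statement, and fix $(\lambda,z,z')\in\mathcal{T}$. The function $U$ is constant on each of the compact lines \eqref{lines}. In general, two lines $\Lambda(\lambda,p,\tilde p)$ and $\Lambda(\lambda,\tilde p,\tilde p)$ meet at $t_0=0$, and they contain $\iota(\lambda,p)$ and $\iota(\lambda,\tilde p)$, respectively. Hence the continuous function $h(\zeta)=U(\iota(\lambda,p_\zeta))$ satisfies
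\[
h(e^i\zeta)=h(\zeta),\qquad h(1)=U(\iota(\lambda,p')).
\]
The first identity shows that $h$ is constant on the unit circle. The maximum property, applied to the disc $\zeta\mapsto\iota(\lambda,p_\zeta)$, then gives $h(0)\leq h(1)$. That is,
\[
U\big(\iota(\lambda,(z,0))\big)\leq U\big(\iota(\lambda,(z',0))\big)\qquad\text{for all }(\lambda,z,z')\in\mathcal{T}.
\]

The function
\[
f(\lambda,x,a)=U\big(\iota(\lambda,((x,ax),0))\big)
\]
is defined and continuous on $\C\times(\C^2\setminus\{0\})\times\C$, because the point at which $U$ is evaluated lies on a line of the fourth type in \eqref{lines}. We have just shown that $f$ satisfies the hypotheses of Lemma~\ref{rigid}. Since $\iota(\lambda,\zeta p)=\zeta\cdot\iota(\lambda,p)$, that lemma gives $U(4e)\leq U(e)$ for all nonzero $e\in N_o$. Thus $U$ is bounded above on $N_o$ by its maximum over the closed unit disc of $N_o$.
\end{proof}

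\section{Manifolds without continuous exhaustions}\label{sec:main}

The manifold $X_0$ of Proposition~\ref{gluing} has large dimension. We reduce it by a standard Bertini argument; compare \cite{kleiman-altman}.

\begin{lemma}\label{bertini}
Let $X_0$ be a connected projective manifold of dimension $n_0>6$, and let $\emptyset\neq Z'\subset T\subsetneq X_0$ be closed algebraic subsets with $\dim Z'\leq5$. Then there is an irreducible normal subvariety $Y\subset X_0$ of dimension $6$ such that $Z'\subset Y\not\subset T$.
\end{lemma}

\begin{proof}
Choose an ample line bundle $\mathcal{A}$ such that $\mathcal{I}_{Z'}\otimes\mathcal{A}$ is globally generated, where $\mathcal{I}_{Z'}$ is the reduced ideal sheaf. Let $Y$ be the zero scheme of $n_0-6$ general sections of this sheaf. The linear system has no base points outside $Z'$. Hence $Y\setminus Z'$ is smooth of dimension $6$ at each of its points, and $\dim(Y\cap T)\leq5$. Every component of $Y$ has dimension at least $6$, and $Y\supset Z'$ is non-empty. So $Y$ is a complete intersection of pure dimension $6$, and it is not contained in $T$.

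At a general point of a $5$-dimensional component of $Z'$, the differentials of the sections of $\mathcal{I}_{Z'}\otimes\mathcal{A}$ span the conormal space, which has dimension $n_0-5$. The differentials of $n_0-6$ general sections are therefore independent at such a point. It follows that the singular locus of $Y$ has dimension at most $4$. Being Cohen--Macaulay, $Y$ is normal by Serre's criterion.

Finally, $H^j(X_0,\mathcal{A}^{-k})=0$ for $j<n_0$ and $k>0$ by the Kodaira vanishing theorem. The Koszul resolution of $\OO_Y$ then gives $H^0(Y,\OO_Y)=\C$. Thus $Y$ is connected and normal, hence irreducible.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
For every $n\geq6$ there exist a connected projective manifold $X$ of dimension $n$, a nef and big line bundle $L$ on $X$ and a point $x_0\in X$ such that
\begin{enumerate}
\item $L$ has a bounded semipositive metric;
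\item every continuous plurisubharmonic function on the total space $M$ of $L^{-1}$ is constant on the fiber over $x_0$.
\end{enumerate}
Consequently, $M$ is a connected quasi-projective manifold of dimension $n+1$ that has a locally bounded plurisubharmonic exhaustion but no continuous plurisubharmonic exhaustion.
\end{theorem}

\begin{proof}
It suffices to prove (1) and (2) for $n=6$, since both pass to $L\boxtimes\OO(1)$ on $X\times\PP^{n-6}$, as do nefness and bigness.

By Lemma~\ref{hypotheses}, we may apply Proposition~\ref{gluing} to the triple $(P,Z,F)$ of Section~\ref{sec:curves}. Let $X_0$, $\pi$, $D$ and $m$ be the resulting objects, and put
\[
L_0=\pi^*F\otimes\OO((m+1)D).
\]
By \eqref{dimension} and Lemma~\ref{bertini}, there is an irreducible normal $6$-dimensional subvariety $Y\subset X_0$ that contains $Z'$ and is not contained in $Z\cup D$. Let $\sigma\colon X\to Y$ be a projective resolution of singularities. Its fibers are connected by Zariski's main theorem. Set $L=\sigma^*L_0$, and choose $x_0\in\sigma^{-1}(o)$, where $o$ is the point of Proposition~\ref{obstruction}.

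Write $L=L_1\otimes L_2$, where
\[
L_1=\sigma^*\big(\pi^*F\otimes\OO(mD)\big),\qquad L_2=\sigma^*\OO(D).
\]
Locally bounded plurisubharmonic weights remain so under holomorphic pull-back. Hence $L_1$ and $L_2$ have bounded semipositive metrics, which proves (1). Restricting these metrics to curves shows that $L_1$ and $L_2$ are nef. The smooth semipositive curvature form of $L_2$ is strictly positive on a non-empty open set, because $Y\not\subset Z\cup D$. Therefore $c_1(L)^6\geq c_1(L_2)^6>0$, and $L$ is nef and big.

To prove (2), let $u$ be a continuous plurisubharmonic function on $M$, and let $M'$ be the total space of $L_0^{-1}|_Y$. The natural map $\tilde\sigma\colon M\to M'$ is a proper surjection whose fibers are compact connected analytic sets. By the maximum principle, $u$ is constant on these fibers. Hence $u=U\circ\tilde\sigma$ for a function $U$ on $M'$, and $U$ is continuous because $\tilde\sigma$ is proper.

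We claim that $U$ has the maximum property. Let $g\colon\Sigma\to M'$ be a holomorphic map from a connected Riemann surface. The analytic set
\[
\tilde\Sigma=\{(s,e)\in\Sigma\times M\suchthat g(s)=\tilde\sigma(e)\}
\]
maps properly onto $\Sigma$ with connected fibers, so it is connected. If $U\circ g$ attains its supremum, then the plurisubharmonic function $(s,e)\mapsto u(e)$ attains its supremum on $\tilde\Sigma$. It is then constant on $\tilde\Sigma$, and the claim follows.

The canonical section of $\OO(D)$ has no zeros on $Z$, and $\OO_{\PP^1}(7)$ is trivial over $\{\lambda\neq\infty\}$. These trivializations identify $N'$ with the part of $M'$ over $Z'\cap\{\lambda\neq\infty\}$. By Proposition~\ref{obstruction}, $U$ is bounded above on the fiber over $o$. The restriction of $u$ to the fiber over $x_0$ is thus a subharmonic function on $\C$ that is bounded above, and so it is constant. This proves (2).

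Finally, consider the norm on $L^{-1}$ dual to the metric in (1). In a local trivialization it has the form $(x,\zeta)\mapsto|\zeta|e^{\phi(x)}$ with $\phi$ bounded and plurisubharmonic. It is therefore a locally bounded plurisubharmonic function on $M$. It is an exhaustion, since $X$ is compact and the norm is comparable to a smooth one. On the other hand, no exhaustion is constant on a closed non-compact set such as a fiber. By (2), $M$ has no continuous plurisubharmonic exhaustion.
\end{proof}

\begin{corollary}
The line bundle $L$ of Theorem~\ref{main} has no continuous semipositive metric. For every smooth form $\theta\in c_1(L)$ and every continuous function $f$ on $X$, the envelope
\[
P_\theta f=\sup\{\varphi\suchthat\varphi\text{ is $\theta$-plurisubharmonic},\ \varphi\leq f\}
\]
is bounded and discontinuous.
\end{corollary}

\begin{proof}
The norm dual to a continuous semipositive metric would contradict Theorem~\ref{main}(2). By the $\partial\bar\partial$-lemma, $\theta$ is the curvature of a smooth metric on $L$. So there exist bounded $\theta$-plurisubharmonic functions, but no continuous ones. The first fact shows that $P_\theta f$ is bounded. Since $f$ is continuous, the upper semicontinuous regularization of $P_\theta f$ belongs to the defining family. Hence $P_\theta f$ is $\theta$-plurisubharmonic, and it cannot be continuous.
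\end{proof}

\begin{remark}
Part (2) of Theorem~\ref{main} also holds for plurisubharmonic functions that are continuous with values in $[-\infty,\infty)$, as one sees by taking maxima with constants. It implies that no exhaustion of $M$ is a pointwise limit of continuous plurisubharmonic functions on $M$. It also shows that the hull of a single point with respect to the continuous plurisubharmonic functions can be non-compact, although the hull of every compact set with respect to all plurisubharmonic functions is relatively compact.
\end{remark}

\begin{remark}
We do not claim that the dimension is optimal. Condition (A) implies (B) for surfaces by \cite[Theorem~1.3]{chen-xiao}, and our construction does not decide dimensions three to six.
\end{remark}

\end{document}
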